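# Sharp surface order large deviations for 2D FK-percolation and Potts models above the correlation length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the exact surface order rate at which the largest FK cluster in a box of $\mathbb Z^2$ fails to have its typical density. For $1\le q\le4$ the asymptotics is uniform as $p$ decreases to the critical point, provided only that the box is large compared with the correlation length. In the same regime we prove a large deviation principle for the Potts models. For the Ising model, this gives the Wulff construction in the regime conjectured by Cerf and Messikh.

## 1. Introduction and statement of results

This paper identifies the surface order large deviation rate for the largest cluster of planar FK-percolation. For $1\le q\le 4$, it shows that this rate, and the corresponding theory for the Potts models, remain valid arbitrarily close to the critical point.

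Couronné and Messikh [13] carried Pisztora's coarse graining [25] over to the plane. They proved that a box of side $n$ contains a crossing cluster of the right density and few other large clusters, outside an event of probability between $e^{-Cn}$ and $e^{-cn}$. By [5], their hypothesis holds for all $p>p_c=\sqrt q/(1+\sqrt q)$. Their constants depend on $p$ and are not identified. At a fixed temperature, exact rates are the subject of the Wulff construction, obtained with contours in [2, 3, 15, 22] and with blocks and geometric measure theory in [6, 9, 12].

Less is known near criticality. For Bernoulli percolation, [7] gives a law of large numbers for the largest cluster in boxes much larger than the correlation length. For $q=2$, Cerf and Messikh proved block estimates for $n\ge c(p-p_c)^{-a}$ with $a>5$ [10]. They also proved a large deviation principle with a round Wulff crystal when $n(T_c-T)^{20}\to\infty$ and $\log n/\log\frac1{T_c-T}$ stays bounded [11], and conjectured that the exponent $20$ can be replaced by $1$. To our knowledge, these are the best results on near-critical phase coexistence. The more recent works [14, 17] provide crossing and two-point estimates at the scale of the correlation length.

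Our aim is to obtain exact rates in every box which is large compared with the correlation length. At fixed $p$, the rate we find is the one suggested by the Wulff construction, so the main point is uniformity. We follow the general scheme of [6, 9, 12] and use the crossing estimates of [17, 18, 19]. Three further ingredients are needed.

- The surface tension must be reached uniformly at large multiples of the correlation length. We use approximate subadditivity and a convex hull argument in the spirit of [1]. For $q<4$, finer two-point asymptotics are proved in [14].
- The density of the infinite cluster tends to $0$, so volumes must be controlled in relative terms. We use a moment method of the kind found in [7, 23].
- Modifying edges one at a time is too expensive near $p_c$. We replace the usual interface lemma by a slicing argument.

### 1.1. Statement of results

Let $B(n)=(-n/2,n/2]^2\cap\mathbb Z^2$, and let $\mathcal R(p,q,B(n))$ be the set of FK measures on $B(n)$ with arbitrary boundary conditions. The free one is $\Phi^f$. Clusters are formed with the open edges of $B(n)$ only. For $p>p_c$, let $\phi=\Phi_\infty^{p,q}$ be the infinite volume measure, $\theta$ the density of its infinite cluster, and $\hat p<p_c$ the dual parameter. The surface tension, the correlation length and the Wulff shape are
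$$\tau(x)=-\lim_{k\to\infty}\frac1k\log\Phi_\infty^{\hat p,q}[0\leftrightarrow\lfloor kx\rfloor],\qquad \xi=\frac1{\tau(e_1)},\qquad W=\{t:\ t\cdot x\le\tau(x)\ \ \forall x\}.$$
The function $\tau$ is a norm with the symmetries of the square, so the area of $W$ satisfies $2\le\xi^2|W|\le4$. Set
$$I_p(\varepsilon)=\min\big\{1/\xi,\ \sqrt{\varepsilon|W|}\big\}.$$
The first term is the cost of a straight cut across the unit square. The second is the cost of cutting off a quarter of a Wulff shape, of area $\varepsilon$, in a corner.

Throughout, $p$ varies in a set $\Pi$ of one of two kinds:

- a *compact range* $[p_0,p_1]\subset(p_c,1)$, with $q\ge1$ arbitrary;
- a *critical range* $(p_c,p_1]$, with $p_1<1$ and $1\le q\le4$.

The constants $c,C>0$ depend only on $q$ and $\Pi$, and may change from line to line.

Let $\mathbb J_L$ be the set of clusters of diameter larger than $L$ which are not of maximal volume. Let $K_0=K_0(n,\varepsilon,L)$ be the event that there is a unique cluster $\mathcal C_m$ of maximal volume and that
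$$\big||\mathcal C_m|-\theta n^2\big|<\varepsilon\theta n^2,\qquad \sum_{\mathcal C\in\mathbb J_L}|\mathcal C|<\varepsilon\theta n^2 .$$
Let $K$ be the event that, in addition, $\mathcal C_m$ touches the four sides of $B(n)$. This is the event of [13], with their $\varepsilon$ written as $\varepsilon\theta$.

**Theorem 1.** *Let $\varepsilon\in(0,1/2)$ and $\delta>0$. There exists $A$ such that the following holds for all $p\in\Pi$, $n\ge A\xi$, $L\ge A\xi$ and $\Phi\in\mathcal R(p,q,B(n))$.*

*(i) $\Phi[K_0^c]\le\exp(-nI_p(\varepsilon)+\delta n/\xi)$.*

*(ii) $\Phi[K_0^c]\ge(2+\xi)^{-C}\exp(-nI_p(\varepsilon)-\delta n/\xi)$. For $\Phi=\Phi^f$ the prefactor can be omitted.*

*(iii) Unless $q=4$ and $\Pi$ is a critical range, $\Phi[K_0\setminus K]\le\exp(-cn/\xi)$.*

Taking $\Pi=\{p\}$ recovers the theorem of [13]. Whenever (iii) applies and $\varepsilon$ is small enough, we obtain
$$\sup_{\Phi\in\mathcal R(p,q,B(n))}\Phi[K^c]=\exp\Big(-(1+o(1))\,n\sqrt{\varepsilon|W|}\Big)$$
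as $n/\xi\to\infty$ and $L/\xi\to\infty$, uniformly in $p\in\Pi$.

The condition on $n$ is optimal: if $n/\xi$ stays bounded, then $\Phi^f[K^c]$ is bounded below, by (P2) in Section 2. Critical ranges cannot be allowed for $q>4$. Indeed, $\xi$ then stays bounded and $\theta$ stays bounded below, while the free measure at $p_c$ has exponential decay [16]. We do not obtain (iii) for $q=4$ in a critical range, where even the critical crossing estimate that we use is expected to fail [18].

We turn to the Potts models. Let $q\ge2$ be an integer. Sample the wired measure on $B(n)$, give colour $1$ to the clusters meeting $\partial B(n)$, and give independent uniform colours in $\{1,\dots,q\}$ to the others. The resulting colouring $\chi$ is the Potts model with boundary condition $1$. Let $\mathbf u_1,\dots,\mathbf u_q\in\mathbb R^{q-1}$ be the vertices of a regular simplex inscribed in the unit sphere. Put $Q=(-1/2,1/2)^2$ and
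$$\mu_n=\frac1{\theta n^2}\sum_{x\in B(n)}\mathbf u_{\chi(x)}\,\delta_{x/n}.$$
We equip the vector measures on $\overline Q$ with the weak topology.

For a norm $\sigma$ and a partition $F=(F_1,\dots,F_k)$ of an open set $U$, write
$$P_\sigma(F_i;U)=\int_{\partial^*F_i\cap U}\sigma(\nu_i)\,d\mathcal H^1,\qquad \mathcal P_\sigma(F;U)=\frac12\sum_iP_\sigma(F_i;U).$$
Here $\partial^*F_i$ is the reduced boundary and $\nu_i$ its outer normal, and the value is $+\infty$ if the perimeter is infinite. Suppose that $\mu=\mu_F:=\sum_i\mathbf u_i1_{F_i\cap Q}\,dx$ for a partition $F$ of $2Q$ into $q$ parts with $F_1\supset2Q\setminus Q$. We then set $\mathcal J(\mu)=\mathcal P_\sigma(F;2Q)$. Otherwise we set $\mathcal J(\mu)=+\infty$.

**Theorem 2.** *Consider a sequence $(p,n)$ with $p\in\Pi$ and $n/\xi\to\infty$, along which $\xi\tau$ converges to a norm $\sigma$. Then $\mu_n$ satisfies the large deviation principle with speed $n/\xi$ and good rate function $\mathcal J$.*

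The convergence of $\xi\tau$ always holds along a subsequence. For $q=2$ the limit at $p_c$ is known, which gives the following statement.

**Corollary 3.** *Consider the Ising model on $B(n)$ with plus boundary condition, and let $\beta\downarrow\beta_c$ with $(\beta-\beta_c)n\to\infty$. Then $\mu_n$ satisfies the large deviation principle with speed $(\beta-\beta_c)n$ and rate four times the Euclidean perimeter of the minus phase.*

*For $0<v<\pi/4$, the probability that the total magnetization is at most $(1-2v)m^*(\beta)n^2$ equals*
$$\exp\big(-(8\sqrt{\pi v}+o(1))(\beta-\beta_c)n\big).$$
*Given this event, $\mu_n$ concentrates on the measures $(1-2\cdot1_D)\,dx$, where $D\subset\overline Q$ is a disc of area $v$.*

### 1.2. Organization of the paper

Section 2 fixes the notation and lists the results we quote. Section 3 contains connectivity estimates which are uniform in $p$. Section 4 builds the block process and bounds the probability of its macroscopic profiles. The theorems are proved in Section 5.

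## 2. Preliminaries

**Norm and the lattice.** Distances, diameters and neighbourhoods refer to the supremum norm $|\cdot|$. The Euclidean norm is $\|\cdot\|$. We put $\Lambda_r(x)=x+[-r,r]^2$ and $\Lambda_r=\Lambda_r(0)$. An edge is *in* $D\subset\mathbb R^2$ if its midpoint is. A *dual path* is a path of the dual lattice crossing only closed edges, and $\overset*\leftrightarrow$ denotes connection by such a path. We ignore integer parts, and crossings of tilted rectangles are understood up to a bounded distance from the sides. These bounded errors only affect constants.

Let $\ell=\lceil\xi\rceil+100$. Since $\xi\ge c$ on $\Pi$, we have $\xi\le\ell\le C\xi$. Also $|x|/\xi\le\tau(x)\le2|x|/\xi$.

**FK measures.** An *FK measure on $D$* is one on the edges in $D$, with any boundary condition. We use freely the FKG inequality, the Markov property, the comparison between boundary conditions, finite energy and duality [21].

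One consequence will be used repeatedly. Condition on the outermost open circuit in $D$ surrounding a given set, and on the edges outside it. The law inside the circuit is then wired, so it dominates the restriction of every FK measure on $D$.

**Crossing estimates.** Let $S$ be a horizontal or vertical $2d\times d$ rectangle and $S^+$ its $d$-neighbourhood. The following hold for all $p\in\Pi$.

- **(P1)** Under any FK measure on $S^+$, an open path crosses $S$ in the long direction with probability at least $c$.
- **(P2)** If $d\le\ell$, the same holds for a dual path.
- **(P3)** Unless $q=4$ and $\Pi$ is a critical range, (P1) also holds under any FK measure on $S$ itself.

In a compact range, $\ell$ is bounded and (P2) is finite energy. Properties (P1) and (P3) follow from [13, Theorem 5], [5] and monotonicity in $p$.

In a critical range, (P1) and (P3) follow by monotonicity from the estimates at $p_c$ in [19] and [18, Theorem 1.2]. Property (P2) is the crossing estimate at $\hat p$ below the characteristic length [17, Theorem 2.1], combined with the fact that this length is comparable to $\xi$ [17, Theorem 1.3].

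By the usual gluing, an annulus of fixed aspect ratio contains a surrounding open circuit with probability at least $c$, under any FK measure on it. The same holds for dual circuits at scales at most $C\ell$. Moreover, a dual path follows a given segment of length $m\ell$ within distance $C\ell$ with probability at least $e^{-C(m+1)}$.

**Sets of finite perimeter.** Partitions carry the $L^1$ topology. Let $\sigma$ be a norm with the symmetries of the square, and let $W_\sigma=\{t:t\cdot x\le\sigma(x)\ \forall x\}$. We quote three facts.

- The sublevel sets of $\mathcal P_\sigma(\cdot\,;U)$ are compact when $U$ is a square. In a partition of finite perimeter, $\mathcal H^1$-almost every point of $U\cap\bigcup_i\partial^*F_i$ lies on exactly two reduced boundaries, with opposite normals [4, Chapters 3 and 4].
- The Wulff inequality $P_\sigma(G;\mathbb R^2)\ge2\sqrt{|W_\sigma||G|}$ holds for bounded $G$, with equality for dilates of $W_\sigma$ [20].
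- Every finite partition of a square with finite perimeter is an $L^1$ limit of polygonal partitions, with convergence of $\mathcal P_\sigma$ [8].

## 3. Connectivity in boxes

We begin with upper bounds on dual connections.

**Lemma 4.** *For all $x,y$, we have $\phi[\Lambda_\ell(x)\overset*\leftrightarrow\Lambda_\ell(y)]\le Ce^{-\tau(y-x)}$.*

*Proof.* We may assume that $x=0$, $y\in\mathbb Z^2$ and $|y|\ge10\ell$. Call the probability $a$. Intersect $k$ consecutive translates of the event by multiples of $y$, and add a dual circuit in each annulus $\Lambda_{2\ell}(jy)\setminus\Lambda_\ell(jy)$. By (P2) and FKG,
$$\phi[\Lambda_{2\ell}\overset*\leftrightarrow\Lambda_{2\ell}(ky)]\ge c(ca)^k .$$
For fixed $p$, the left side is $e^{-k\tau(y)+o(k)}$. Hence $ca\le e^{-\tau(y)}$. $\square$

**Lemma 5.** *(a) Let $r\ge\ell$. Under any FK measure on $\Lambda_{2r}$, the probability that $\Lambda_r$ contains a dual path of diameter at least $r/100$ is at most $Ce^{-cr/\ell}$.*

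*(b) Let $m\ge C$, let $D'$ be convex with diameter at most $m\ell$, and let $D$ be its $\ell(\log m)^2$-neighbourhood. If $\mathcal A$ is decreasing and determined by the edges in $D'$, then $\Phi[\mathcal A]\le2\Phi'[\mathcal A]$ for any two FK measures $\Phi,\Phi'$ on $D$. Either of them may be replaced by $\phi$.*

*Proof.* Consider convex sets $D'\subset D$ and a decreasing event $\mathcal A$ determined by $D'$. Let $G$ be the event that an open circuit in $D\setminus D'$ surrounds $D'$. Let $g$ be the least probability of $G$ under an FK measure on $D\setminus D'$. Conditioning on the edges in $D'$ gives the first inequality below, and conditioning on the outermost circuit gives the second:
$$g\,\Phi[\mathcal A]\le\Phi[\mathcal A\cap G]\le\Phi'[\mathcal A].\tag{1}$$
This also applies to $\phi$, which is a mixture of FK measures on $D$.

Under $\phi$, the bound in (a) follows from Lemma 4 by summing over $C(r/\ell)^4$ pairs of boxes. For $D'=\Lambda_r$ and $D=\Lambda_{2r}$, (P1) gives $g\ge c$. So (1) proves (a).

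In (b), if $G$ fails, then a dual path crosses $D\setminus D'$. Apply (a) to at most $Cm^2$ boxes of size $\ell(\log m)^2/10$ covering the middle of this layer. This gives $1-g\le Cm^2e^{-c(\log m)^2}\le1/2$. $\square$

The next lemma is a matching lower bound.

**Lemma 6.** *Let $s\ge C$ and $x,y\in\mathbb R^2$. Let $T$ be the $Cs\ell$-neighbourhood of the segment $[x,y]$. Under any FK measure on $T$, a dual path in $T$ joins $\Lambda_{Cs\ell}(x)$ to $\Lambda_{Cs\ell}(y)$ with probability at least*
$$c\exp\big(-(1+C/\sqrt s)\,\tau(y-x)\big).$$

*Proof.* Fix $u$ with $\|u\|=1$. For $m\ge3$ put
$$g(m)=\phi\big[\Lambda_\ell\overset*\leftrightarrow\{z:z\cdot u\ge m\ell\}\big],\qquad h=-\log g,\qquad\kappa=\ell\min\{\tau(z):z\cdot u=1\}.$$
Then $c\le\kappa\le C$. By the definition of $\tau$, for each fixed $p$ we have $\limsup_m h(m)/m\le\kappa$.

By (P2), $g(m)\ge e^{-Cm}$. Lemma 4 therefore provides a constant $a$ with the following property: requiring the path to stay in $\Lambda_{am\ell}$ divides $g(m)$ by at most $2$.

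Let $m$ be large and $m'=2m+\sqrt m$. Consider a path in $\Lambda_{am'\ell}$ from $\Lambda_\ell$ to the level $z\cdot u=m'\ell$. It has an initial piece ending at its first visit to level $m\ell$. It has a final piece starting at its last visit to level $(m+\sqrt m-2)\ell$.

A final piece exists with probability at most $Cm\,g(m)$, by a union bound on its starting box. The two pieces lie in convex sets at distance at least $c\ell\sqrt m$ from each other. By Lemma 5(b), an initial piece exists with conditional probability at most $2g(m)$. Hence
$$h(2m+\sqrt m)\ge2h(m)-\log(Cm).$$
Iterate along $m_0=m$, $m_{j+1}=2m_j+\sqrt{m_j}$. Since $m_j\le3^jm$, we get
$$2^{-j}h(m_j)\ge h(m)-C\log m,\qquad 2^{-j}m_j\le m+C\sqrt m .$$
Letting $j\to\infty$ yields
$$h(m)\le\kappa m+C\sqrt m.\tag{2}$$

Let $\Sigma$ be the set of $z\in\mathbb Z^2$ with $10\ell\le|z|\le C_1s\ell$ such that
$$\phi[\Lambda_\ell\overset*\leftrightarrow\Lambda_\ell(z)\text{ in }\Lambda_{C_1s\ell}]\ge e^{-s-C_1\sqrt s},$$
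where $C_1$ is a large constant. Apply (2) with $m=s/\kappa$, confine the path, and take a union bound on its endpoint. We find $z\in\Sigma$ with $z\cdot u\ge(s-2\kappa)\ell/\kappa$. Now $\ell/\kappa=\max\{z\cdot u:\tau(z)\le1\}$, and $u$ is arbitrary. Thus the convex hull of $\Sigma$ contains $\{\tau\le s-C\}$.

Put $J=\tau(y-x)/(s-C)$. By Carathéodory's theorem, $(y-x)/J=\sum_{i\le3}\lambda_iz_i$ is a convex combination of points of $\Sigma$. The points $x+\sum_i\lfloor j\lambda_i\rfloor z_i$, for $0\le j\le J$, stay within $Cs\ell$ of $[x,y]$. They can be joined by at most $J$ steps from $\Sigma$ in total.

Realize every step by a dual path, and glue consecutive paths by dual circuits of size $\ell$. By Lemma 5(b), (P2) and FKG, this has probability at least $c\,(ce^{-s-C_1\sqrt s})^J$. $\square$

We now compare open connections with $\theta$.

**Lemma 7.** *(a) For $1\le d\le\ell$ and any FK measure $\Phi$ on $\Lambda_d$,*
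$$\Phi[0\leftrightarrow\partial\Lambda_d]\le C\theta(\ell/d)^{1/2}.$$
*Moreover $\theta\ge c\ell^{-1/2}$.*

*(b) As $r/\ell\to\infty$, we have $\Phi[0\leftrightarrow\partial\Lambda_r]=(1+o(1))\theta$, uniformly in $p\in\Pi$ and in the FK measure $\Phi$ on $\Lambda_{4r}$.*

*Proof.* Let $G_d$ be the event that an open circuit in $\Lambda_d$ surrounds $\Lambda_{d/2}$. Whether the outermost such circuit is connected to infinity does not depend on the edges inside it. Conditioning on it and using FKG, we get, for any FK measure $\Phi$ on $\Lambda_d$,
$$\theta\ge\phi[G_d]\,\phi[\Lambda_{d/2}\leftrightarrow\infty]\,\Phi[0\leftrightarrow\partial\Lambda_d].\tag{3}$$
By Lemma 4, the first two factors tend to $1$ as $d/\ell\to\infty$. This gives the upper bound in (b). For the lower bound, Lemma 5(a) gives $\Phi[G_{2r}]\to1$. Given the outermost circuit, $0$ is connected to it with probability at least $\theta$.

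For (a), by (3) and finite energy it suffices to prove
$$\phi[\Lambda_d\leftrightarrow\infty]\ge c(d/\ell)^{1/2}.$$
For $d\ge\ell/10$ this follows from (P1) and the previous paragraph. So let $d<\ell/10$.

By (P1) and (P2), with probability at least $c$ the top quarter of $\Lambda_\ell$ is crossed horizontally by an open path and the bottom quarter by a dual path. An interface then crosses $\Lambda_\ell$ horizontally, with an open path on one side and a dual path on the other. It meets the vertical axis, which we cover by $C\ell/d$ boxes. Hence, with probability at least $cd/\ell$, the box $\Lambda_d$ is joined to $\partial\Lambda_{\ell/2}$ both by an open path and by a dual path.

These two events are negatively correlated. Since $\hat p<p$, the dual one is no more likely than the open one, up to rounding. Therefore $\phi[\Lambda_d\leftrightarrow\partial\Lambda_{\ell/2}]^2\ge cd/\ell$. We conclude by gluing with $G_{\ell/2}$ and $\{\Lambda_{\ell/4}\leftrightarrow\infty\}$. $\square$

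A *cell* is a half-open square of the grid $\ell\mathbb Z^2$. For $x_1,\dots,x_k\in B(n)$, let $H(x_1,\dots,x_k)$ be the event that each $x_i$ is connected to $\partial\Lambda_\ell(x_i)$, to $\partial B(n)$, or to some $x_j$ with $j\ne i$. A vertex is considered connected to itself.

**Lemma 8.** *Let $\Phi\in\mathcal R(p,q,B(n))$ and let $b$ be a cell. Let $\Phi'$ be $\Phi$ conditioned on any configuration outside the $\ell$-neighbourhood of $b$. Then, for all $k\ge1$,*
$$\sum_{x_1,\dots,x_k\in b\cap B(n)}\Phi'[H(x_1,\dots,x_k)]\le k!\,(C\theta\ell^2)^k.$$

*Proof.* Truncate all distances so that they lie in $[1,\ell]$. Let $\rho(x)$ be the distance from $x$ to $\partial B(n)$. Let $d_i^-$ and $d_i^+$ be the distances from $x_i$ to $\{x_j:j<i\}$ and to $\{x_j:j>i\}$. Put $d_i=\min(\rho(x_i),d_i^-,d_i^+)$.

The boxes $\Lambda_{d_i/3}(x_i)$ with $d_i\ge10$ are disjoint and contained in $B(n)$. On $H$, each of them is crossed from its centre to its boundary. Apply Lemma 7(a) to them successively, and use $\theta\ge c\ell^{-1/2}$ for the other indices. With $w=(\ell/\rho)^{1/2}$, this gives
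$$\Phi'[H]\le(C\theta)^k\prod_i(\ell/d_i)^{1/2}\le(C\theta)^k\prod_iw(x_i)(\ell/d_i^-)^{1/2}(\ell/d_i^+)^{1/2}.$$
Use the Cauchy–Schwarz inequality with weight $\prod_iw(x_i)$, and reverse the order of the indices in one factor. The sum in the statement is then at most
$$(C\theta)^k\sum_{x_1,\dots,x_k}\prod_iw(x_i)\,\ell/d_i^- .\tag{4}$$

We have $\sum_{x\in b}w(x)\le C\ell^2$. Also, uniformly in $y\in b$,
$$\sum_{x\in b}w(x)\frac{\ell}{1\vee|x-y|}\le C\ell^2.$$
To see this, bound $w$ by a sum of four terms, one for each side of $B(n)$. For a given side, bound $|x-y|$ below by $a_\parallel^{3/4}a_\perp^{1/4}$, where $a_\parallel$ and $a_\perp$ are its components along and across that side. Each one-dimensional sum then has singularities of total exponent $3/4<1$.

It follows that $\sum_{x_i}w(x_i)\ell/d_i^-\le Ci\ell^2$. Summing (4) over $x_k,\dots,x_1$, in this order, proves the lemma. $\square$

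The last estimate of this section is the only one that uses (P3).

**Lemma 9.** *Assume (P3), and let $\Phi\in\mathcal R(p,q,B(n))$. With probability at least $1-Ce^{-cn/\ell}$, an open path in the strip $|x_1|\le n/8$ joins the bottom and top sides of $B(n)$.*

*Proof.* Let $a$ be a large constant, $d=a\ell$ and $r=a^2\ell$. We may assume $n\ge100r$. Call a point $z$ of the strip *exposed* if $\Lambda_{2r}(z)$ contains a dual path of diameter at least $r$ which crosses only edges of $B(n)$. We claim that, given the edges outside $\Lambda_{4r}(z)$, this has probability at most $\eta(a)$, where $\eta(a)\to0$ as $a\to\infty$.

By Lemma 5(a), except with probability $Ca^2e^{-ca}$, no dual path of diameter $d/4$ in $\Lambda_{2r}(z)$ stays at distance at least $d/4$ from $\partial B(n)$. A path exposing $z$ must then remain within $d/2+1$ of the bottom side, or of the top side. It therefore passes through at least $a$ consecutive disjoint rectangles of width $d/2$ and height $d$ resting on that side. None of these is crossed vertically by an open path. By (P3), this has probability at most $Ca(1-c)^a$, which proves the claim.

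If the required open path does not exist, a dual path crosses the strip horizontally. This produces a self-avoiding $*$-connected path of at least $n/(8r)$ exposed points of $r\mathbb Z^2$. A fixed fraction of these points have disjoint boxes $\Lambda_{4r}$. For $a$ large, the Peierls bound finishes the proof. $\square$

## 4. Renormalization

From now on we consider a sequence $(p,n,\Phi)$ with $p\in\Pi$ and $\Phi\in\mathcal R(p,q,B(n))$, such that
$$N:=n/\xi\to\infty,\qquad\xi\tau\to\sigma.\tag{5}$$
The norm $\sigma$ has the symmetries of the square, and $\sigma(e_1)=1$. All limits are taken along this sequence. An event is *negligible* if $N^{-1}\log$ of its probability tends to $-\infty$. We set $M=\ell\lceil N^{1/3}\rceil$.

A vertex $x\in B(n)$ is *$r$-long* if it is connected to $\partial\Lambda_r(x)$ or to $\partial B(n)$. Let $V_r(U)$ be the number of $r$-long vertices in $U$.

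**Lemma 10.** *Let $r\le M$ with $r/\ell\to\infty$, and let $\delta>0$. There is $c_\delta>0$ such that the following holds for $n$ large.*

*(a) For every deterministic union $U$ of cells,*
$$\Phi\big[\,\big|V_r(U)-\theta|U\cap B(n)|\big|>\delta\theta n^2\big]\le\exp(-c_\delta N^{4/3}).$$

*(b) There is a decreasing event $Y$ with $\Phi[Y^c]\le\exp(-c_\delta N^{4/3})$ on which every cluster of volume larger than $\delta\theta n^2$ consists of $r$-long vertices.*

*Proof.* We first record a concentration bound. Let $Z_b$ be variables indexed by at most $CN^2$ cells, each determined by the randomness within distance $5M$ of $b$. Suppose that, conditionally on the remaining randomness,
$$\mathbb E\,e^{c|Z_b|}\le C,\qquad|\mathbb EZ_b|\le a_b,$$
where the $a_b$ are deterministic and $\sum_ba_b=o(N^2)$. Then
$$\mathbb P\Big[\Big|\sum_bZ_b\Big|>\delta N^2\Big]\le\exp(-c_\delta N^{4/3}).\tag{6}$$

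Indeed, split the cells into $k\le CN^{2/3}$ classes, within each of which the $5M$-neighbourhoods are disjoint. Condition successively within each class, and apply Hölder's inequality across classes. For $|\lambda|\le c$ this gives
$$\mathbb E\exp\Big(\frac\lambda k\sum_bZ_b\Big)\le\exp\Big(\frac1k\sum_b(|\lambda|a_b+C\lambda^2)\Big).$$
Taking $\lambda=\pm c\min(\delta,1)$ proves (6).

For (a), take $Z_b=(V_r(b)-\theta|b\cap B(n)|)/(\theta\ell^2)$. Lemma 8 gives the exponential moment. Lemma 7(b) gives $a_b=o(1)$ for the cells at distance at least $5M$ from $\partial B(n)$. There are $O(N^{4/3})$ other cells, and for them $a_b\le C$.

For (b), let $Y_b=\max_{\mathcal C}|\mathcal C\cap b|$. For $k\ge2$, $Y_b^k$ is at most the number of $k$-tuples in $b$ for which $H$ occurs. So $Y_b/(\theta\ell^2)$ has a bounded exponential moment. Let $Y$ be the event that $Y_b\le\delta\theta n^2\ell^2/(9r^2)$ for all $b$. This threshold is at least $c\delta\theta\ell^2N^{4/3}$, which gives the bound on $\Phi[Y^c]$. Finally, a cluster containing a vertex which is not $r$-long meets at most $9r^2/\ell^2$ cells. $\square$

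By approximation from inside and outside, (a) also applies to $nU$ for any fixed polygon $U$.

**The block process.** A *block* $\Delta$ is a half-open square of the grid $M\mathbb Z^2$. Let $\Delta^+$ be the concentric square of side $3M$. We only classify the blocks of $B(n)$ whose centre is at distance more than $4M$ from $\partial B(n)$. Such a block is *good* if $\Delta^+$ contains no dual path of diameter at least $M/10$, and *bad* otherwise.

By planar duality, a good block is crossed by an open path, and all open paths of diameter at least $M/5$ in $\Delta^+$ belong to one cluster. We call this cluster the *label* of $\Delta$. Two good blocks which touch have the same label. Every $M$-long vertex of a good block belongs to its label.

Let $D_R$ be the event that there are at most $RN^{2/3}$ bad blocks.

**Lemma 11.** *Fix $R\ge1$ and $\delta>0$. For $n$ large, $\Phi[D_R^c]\le e^{-cRN}$. Moreover, outside a negligible event, every union $U$ of blocks of $B(n)$ whose boundary has at most $RN^{2/3}$ block sides satisfies $V_M(U)\ge\theta|U|-\delta\theta n^2$.*

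*Proof.* By Lemma 5(a), a block is bad with probability at most $Ce^{-cN^{1/3}}$, whatever the edges at distance more than $3M$ from its centre. Among $RN^{2/3}$ bad blocks, a fixed fraction have disjoint such neighbourhoods. These can be chosen in $\exp(O(N^{2/3}\log N))$ ways, and the first claim follows.

The number of sets $U$ is also $\exp(O(N^{2/3}\log N))$. So the second claim follows from Lemma 10(a). $\square$

On $D_R$ there are at most $CRN^{2/3}$ labels. Furthermore, for any family of clusters, the union of the good blocks with label in that family has at most $CRN^{2/3}$ boundary sides.

Fix $k$. A colouring $\chi$ of the clusters with colours $1,\dots,k$ defines a partition $E^\chi$ of $Q$. For $i\ge2$, $nE_i^\chi$ is the union of the good blocks whose label has colour $i$. The set $E_1^\chi$ is the rest of $Q$. On $D_R$ we have $\mathcal P_\sigma(E^\chi;Q)\le CR$ for every $\chi$.

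**Proposition 12.** *For every closed set $\mathcal K$ of partitions of $Q$ into $k$ parts,*
$$\limsup\frac1N\log\Phi[\exists\chi:E^\chi\in\mathcal K]\le-\inf_{F\in\mathcal K}\mathcal P_\sigma(F;Q).$$

*Proof.* A *test functional* is a finite sum
$$T(F)=\sum_j\int_{F_{i_j}}t_j\cdot\nabla\psi_j\,dx$$
of the following form. The $Q_j\subset Q$ are disjoint closed squares, possibly tilted. The vector $t_j\ne0$ is an interior point of $W_\sigma$, parallel to a side of $Q_j$. Finally, $\psi_j=\min(1,\lambda\operatorname{dist}(\cdot,Q_j^c))$ for some $\lambda>0$. Such a $T$ is continuous for the $L^1$ topology.

*Step 1. If $0<a<\mathcal P_\sigma(F;Q)<\infty$, then $T(F)>a$ for some test functional.*

By the Gauss–Green formula,
$$\int_{F_i}t\cdot\nabla\psi\,dx=\int_{\partial^*F_i}\psi\,t\cdot\nu_i\,d\mathcal H^1 .$$
Recall also that $\sigma(\nu)=\max_{t\in W_\sigma}t\cdot\nu$. Let $\eta>0$. Up to a set of length $\eta$, the interface $Q\cap\bigcup_i\partial^*F_i$ is a finite disjoint union of compact sets with the following property. Each is contained in one $\partial^*F_i$, and on it $t\cdot\nu_i\ge\sigma(\nu_i)-\eta$ for one nonzero interior point $t$ of $W_\sigma$.

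Cover each compact set by squares of a fine grid parallel to its vector $t$, chosen so that the grid lines carry no length of the interface. For fine enough grids, the squares used for different compact sets are disjoint and lie in $Q$. Shrink all squares slightly, and take $\lambda$ large. Since almost every point of the interface is counted twice in $\sum_iP_\sigma(F_i;Q)$, we obtain $T(F)\ge\mathcal P_\sigma(F;Q)-O(\eta)$.

*Step 2. For every test functional $T$ and every $R$,*
$$\Phi[D_R\cap\{\exists\chi:T(E^\chi)>a\}]\le e^{-(a-o(1))N}.\tag{7}$$

Cut each $Q_j$ into $\lceil\sqrt N\rceil$ strips parallel to $t_j$, of equal Euclidean width $w_j$. For such a strip $S$, obtain $S'$ from $nS$ by removing a margin of width $C\ell(\log N)^2$ along both long sides. Say that $S$ is *cut* if a dual path in $S'$ joins its two long sides.

The function $\psi_j$ is unimodal along every line, with values in $[0,1]$. So any strip contributes at most $\|t_j\|w_j$ to $T(E^\chi)$.

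Suppose that $S$ is not cut. Then an open path $\gamma$ runs along the whole length of $S'$. Consider a cross-section of $nS$, perpendicular to $t_j$, which meets no bad block and is not within a bounded distance of the ends. All blocks meeting it have the same label. It intersects $\gamma$, so this label is the cluster of $\gamma$.

Hence, for every $\chi$, the function $1_{E^\chi_{i_j}}$ is constant on $S$ outside the remaining cross-sections. On $D_R$, these exceptional cross-sections have total rescaled area $O(RN^{-1/2})$, summed over all strips. Since $\int_St_j\cdot\nabla\psi_j\,dx=0$, the strips which are not cut contribute $o(1)$ in total. The event in (7) therefore implies
$$\sum_{S\text{ cut}}\|t_j\|w_j\ge a-o(1).\tag{8}$$

The rotation of $t_j$ by a right angle is also interior to $W_\sigma$. So, for $n$ large, it belongs to $\xi W$. The endpoints $x,y$ of a path cutting $S$ thus satisfy $\tau(y-x)\ge(1-o(1))N\|t_j\|w_j$. By Lemma 4,
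$$\phi[S\text{ is cut}]\le CN^4\exp\big(-(1-o(1))N\|t_j\|w_j\big).$$
Thanks to the margins and Lemma 5(b), twice this bound holds under $\Phi$, conditionally on the edges in all the other sets $S'$. There are $O(\sqrt N)$ strips. Summing over the families of strips which satisfy (8) therefore costs a factor $\exp(O(\sqrt N\log N))$. This proves (7).

*Step 3.* Let $0<a<\inf_{\mathcal K}\mathcal P_\sigma$. The set $\mathcal K\cap\{\mathcal P_\sigma\le CR\}$ is compact. By Step 1, it is covered by finitely many open sets $\{T>a\}$. By (7) and Lemma 11, the upper limit in the statement is at most $-\min(a,cR)$. Let $R\to\infty$, and then let $a$ increase to the infimum. $\square$

**Remark 13.** Take $\Phi$ wired, declare all edges outside $B(n)$ open, and look at the configuration in $B(2n)$. Its conditional law in any region dominates an FK measure on that region. Hence the upper bounds on decreasing events given by Lemma 5 still hold. So do the bound on $D_R^c$ and Proposition 12, with $B(2n)$ and $2Q$ in place of $B(n)$ and $Q$.

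We finish with the lower bound. Let $\Gamma$ be a finite planar graph with straight edges, and let $|\Gamma|_\sigma$ be its total $\sigma$-length. By symmetry, $\sigma$ takes the same value on the tangent and on the normal of an edge. Say that $\Gamma$ is *$\eta$-traced* if the following two conditions hold.

- For each vertex $z$, a dual circuit within distance $\eta n$ of $nz$ surrounds $nz$.
- For each edge $e$, the circuits at its two ends are joined by a dual path within distance $\eta n$ of $ne$.

**Lemma 14.** *Let $\eta>0$. For $n$ large, $\Gamma$ is $\eta$-traced with $\phi$-probability at least $\exp(-(|\Gamma|_\sigma+\eta)N)$. If $\Gamma\subset Q$, the same holds under $\Phi$.*

*Proof.* Surround each vertex by a small square, and prolong the four sides slightly so that they cross. Choose the squares so that all these sides have total $\sigma$-length less than $\eta/2$. Apply Lemma 6 with $s=\sqrt N$ to these sides and to the edges of $\Gamma$. The tubes have width $o(n)$, so the dual paths intersect as required. The FKG inequality concludes the proof. $\square$

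## 5. Proof of the surface order large deviations

We first solve the variational problem. For $0\le v\le1/2$, put $J(v)=\min\{1,\sqrt{v|W_\sigma|}\}$. Under (5), we have $\xi I_p(\varepsilon)\to J(\varepsilon)$.

**Lemma 15.** *Let $0<v\le1/2$. If all parts of a finite partition $F$ of $Q$ have area at most $1-v$, then $\mathcal P_\sigma(F;Q)\ge J(v)$.*

*Proof.* We first show that every $G\subset Q$ satisfies
$$P_\sigma(G;Q)\ge J(\min(|G|,1-|G|)).\tag{9}$$
Assume that $P_\sigma(G;Q)<1$. Since $\sigma(\nu)\ge|\nu|$, the variation of $1_G$ in each coordinate direction is less than $1$. By slicing, $1_G$ is almost everywhere constant on each line of a positive measure set of horizontal lines. The same holds for vertical lines. By Fubini's theorem, almost all these constants agree. Replacing $G$ by its complement if necessary, we may assume that they are $0$.

Choose one such line in each direction, on which both traces of $1_G$ vanish. These two lines cut $G$ into four pieces $G_1,\dots,G_4$, one for each corner of $Q$, and $P_\sigma(G;Q)=\sum_jP_\sigma(G_j;Q)$.

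Reflect $G_j$ in the two sides of $Q$ at its corner. The resulting set has area $4|G_j|$ and perimeter $4P_\sigma(G_j;Q)$. The Wulff inequality gives $P_\sigma(G_j;Q)\ge\sqrt{|W_\sigma||G_j|}$. Summing over $j$ proves (9).

If some $|F_i|\ge1/2$, then $\mathcal P_\sigma(F;Q)\ge P_\sigma(F_i;Q)\ge J(v)$. Otherwise, the concavity of $J$ gives
$$\mathcal P_\sigma(F;Q)\ge\tfrac12\sum_iJ(|F_i|)\ge\sum_i|F_i|\,J(1/2)=J(1/2)\ge J(v).\qquad\square$$

**Proof of Theorem 1.** If the theorem failed, one of its bounds would fail along a sequence with $n/\xi\to\infty$ and $L/\xi\to\infty$. The norms $\xi\tau$ are equicontinuous, so we could extract a subsequence satisfying (5). It is therefore enough to prove the bounds along such sequences. We take $r=\min(M,L/2)$.

*Upper bound (i).* Let $\eta>0$ be small. By Lemma 10 with $\delta=\eta$, outside a negligible event, $Y$ occurs and $V_r(B(n))\le(1+\eta)\theta n^2$.

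Suppose, in addition, that some cluster $\mathcal C$ has volume at least $(1-\varepsilon+2\eta)\theta n^2$. All its vertices are $r$-long, so $|\mathcal C|\le(1+\eta)\theta n^2$. At most $(\varepsilon-\eta)\theta n^2$ vertices outside $\mathcal C$ are $r$-long. Since $\varepsilon<1/2$, $\mathcal C$ is the unique largest cluster. Clusters of diameter larger than $L$ consist of $r$-long vertices, so $K_0$ occurs.

We may thus assume that every cluster has volume less than $(1-\varepsilon+2\eta)\theta n^2$. Work on $D_R$, outside the negligible event of Lemma 11 (applied with $CR$ in place of $R$). The $M$-long vertices of a good block belong to its label. Hence the good blocks with any given label have total area at most $(1-\varepsilon+3\eta)n^2$.

Group the labels by repeatedly merging the two groups of smallest area, until at most three groups remain. Each merger creates a group of area at most $n^2/2$. Colour the groups $1,2,3$. The good blocks cover all of $nQ$ except an area $o(n^2)$, so each part of $E^\chi$ has area at most $1-\varepsilon+4\eta$.

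This is a closed condition on partitions. Proposition 12 and Lemmas 11 and 15 give
$$\limsup\frac1N\log\Phi[K_0^c]\le-\min\big(cR,\ J(\varepsilon-4\eta)\big).$$
Let $R\to\infty$ and $\eta\to0$.

*Crossing (iii).* By Lemma 9, except with probability $Ce^{-cN}$, the two central strips of width $n/4$ are crossed lengthwise. The two crossings belong to one cluster, which touches all four sides.

Every other cluster lies in one of the four corner squares of side $5n/8$. Since $25/64<1/2$, Lemma 10 shows that, outside a negligible event, every other cluster has volume less than $\theta n^2/2$. On $K_0$, the crossing cluster is then $\mathcal C_m$.

*Lower bound (ii).* Let $\varepsilon<\varepsilon'<1/2$ and $\lambda=2\sqrt{\varepsilon'/|W_\sigma|}$. Since $|W_\sigma|\ge2$ and $W_\sigma\subset[-1,1]^2$, we have $\lambda<1$, and a quarter of $\lambda W_\sigma$ fits in a corner of $Q$. It has area $\varepsilon'$ and relative perimeter $\sqrt{\varepsilon'|W_\sigma|}$. The straight cut through the centre of $Q$ has $\sigma$-length $1$.

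So, for any $\delta'>0$, there is a polygonal arc $\Gamma$ with $|\Gamma|_\sigma\le J(\varepsilon)+\delta'$ which splits $Q$ into two parts $Q_1,Q_2$ of area less than $1-\varepsilon$. We take it to meet $\partial Q$ only at its two ends. Choose $\eta$ so small that the $3\eta$-neighbourhoods $U_1,U_2$ of $Q_1,Q_2$ still have area less than $1-\varepsilon$.

Let $\mathcal S$ be the event that every cluster of $B(n)$ is contained in $nU_1$ or in $nU_2$. It is decreasing. By Lemma 10, the decreasing event
$$\mathcal G=Y\cap\{V_r(nU_i)\le(1-\varepsilon)\theta n^2\text{ for }i=1,2\}$$
has probability at least $1/2$, where $Y$ is taken with $\delta=1/2$. On $\mathcal S\cap\mathcal G$, all clusters have volume at most $(1-\varepsilon)\theta n^2$. By FKG,
$$\Phi[K_0^c]\ge\tfrac12\Phi[\mathcal S].$$

For the free measure, $\Phi^f[\mathcal S]\ge\phi[\mathcal S]$. Prolong both ends of $\Gamma$ by $2\eta$ outside $Q$. If the prolonged arc is $\eta$-traced, then $\mathcal S$ occurs. Lemma 14 gives
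$$\Phi^f[\mathcal S]\ge\exp(-(J(\varepsilon)+\delta'+C\eta)N).$$

For a general $\Phi$, stop $\Gamma$ at distance $\eta$ from $\partial Q$, and $\eta$-trace it using Lemma 14. Then join each end to $\partial B(n)$ by a dual path, as follows. By (P2) at scale $\ell$, reaching distance $C\ell$ from the boundary costs $e^{-C\eta N}$. By (P2) at $O(\log\ell)$ geometrically decreasing scales, followed by finite energy, the rest costs $\ell^{-C}$. By FKG,
$$\Phi[\mathcal S]\ge\ell^{-C}\exp(-(J(\varepsilon)+\delta'+C\eta)N).$$
Since $\delta'$ and $\eta$ are arbitrarily small, (ii) follows. $\square$

**Proof of Theorem 2.** We work in the setting of Remark 13, and write $E=E^\chi$ for the Potts colouring. A good block which is not contained in $nQ$ is labelled by the boundary cluster. Hence $E_1\supset2Q\setminus Q$. The map $F\mapsto\mu_F$ is continuous, so $\mathcal J$ has compact sublevel sets.

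*Approximation.* We claim that, for continuous $f$ on $\overline Q$, $\delta>0$ and $R\ge1$, the event
$$D_R\cap\{\|\mu_n(f)-\mu_E(f)\|>\delta\}\tag{10}$$
is negligible.

Consider first the vertices which are not $M$-long. Generate the colouring from independent uniform marks on the vertices, each cluster not meeting $\partial B(n)$ taking the mark of its lexicographically first vertex. For a unit vector $e$, put
$$Z_b=\frac1{\theta\ell^2}\sum_{x\in b\cap B(n),\ x\text{ not }M\text{-long}}f(x/n)\,\mathbf u_{\chi(x)}\cdot e .$$
This variable is determined by the edges and marks within distance $5M$ of $b$. Given the other edges and marks, it is centred, because $\sum_i\mathbf u_i=0$.

Expand $Z_b^{2k}$ and average over the marks. A term vanishes unless each of its $2k$ points shares its cluster with another one, in which case $H$ occurs. By Lemma 8, the conditional $2k$-th moment is at most $(2k)!\,(C\sup|f|)^{2k}$. So (6) applies, and these vertices contribute at most $\delta/2$ outside a negligible event.

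For the $M$-long vertices, divide $Q$ into finitely many squares $U$ on which $f$ oscillates little, and let $\eta>0$. Outside a negligible event, the following two estimates hold on $D_R$ for every $U$.

- By Lemma 10, $V_M(nU)\le(|U|+\eta)\theta n^2$.
- For each $i$, at least $(|E_i\cap U|-\eta)\theta n^2$ of these vertices have colour $i$. This is Lemma 11, applied to the good blocks of colour $i$ contained in $nU$ and at distance more than $4M$ from $\partial B(n)$.

Since $\sum_i|E_i\cap U|=|U|$, the number of $M$-long vertices of colour $i$ in $nU$ is $(|E_i\cap U|+O(\eta))\theta n^2$. Taking $\eta$ small proves the claim.

*Upper bound.* Let $\mathbb M$ be closed and let $0<a<\inf_{\mathbb M}\mathcal J$. The compact set $\mathbb K=\{\mathcal J\le a\}$ is disjoint from $\mathbb M$. So there are continuous functions $f_1,\dots,f_m$ and $\delta>0$ such that
$$\max_j\|\mu(f_j)-\mu'(f_j)\|\ge2\delta\qquad\text{for all }\mu\in\mathbb M,\ \mu'\in\mathbb K.$$
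Let $\mathcal K$ be the set of partitions $F$ with $F_1\supset2Q\setminus Q$ such that $\max_j\|\mu_F(f_j)-\mu'(f_j)\|\ge\delta$ for all $\mu'\in\mathbb K$. This set is closed, and $\mathcal P_\sigma(\cdot\,;2Q)>a$ on it.

By (10), on $D_R$ and outside a negligible event, $\mu_n\in\mathbb M$ implies $E\in\mathcal K$. Proposition 12 and Lemma 11 give
$$\limsup\frac1N\log\mathbb P[\mu_n\in\mathbb M]\le-\min(a,cR).$$
Let $R\to\infty$, and let $a$ increase to $\inf_{\mathbb M}\mathcal J$.

*Lower bound.* Let $\mathbb O$ be an open set containing some $\mu_F$ with $\mathcal J(\mu_F)<\infty$. We may assume that $F$ is polygonal and that $F_1^c$ is compactly contained in $Q$. To see this, contract $F$ slightly towards the origin and approximate it by polygonal partitions using [8]. Then give colour $1$ to everything outside a suitable square compactly contained in $Q$. By Fubini's theorem, the square can be chosen so that this adds arbitrarily little perimeter.

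Let $\Gamma$ be the interface of $F$, so that $|\Gamma|_\sigma=\mathcal J(\mu_F)$. Let $\eta$ be small and $R$ large. By Lemmas 11 and 14, with probability at least $\frac12\exp(-(\mathcal J(\mu_F)+\eta)N)$, the graph $\Gamma$ is $\eta$-traced and $D_R$ occurs.

On this event, consider the good blocks at distance more than $2\eta n$ from $n\Gamma$. Those lying in different components of $\mathbb R^2\setminus n\Gamma$ have different labels. Those lying in bounded components are not labelled by the boundary cluster.

There are at most $CRN^{2/3}$ labels. So, with conditional probability at least $q^{-CRN^{2/3}}=e^{-o(N)}$, all these blocks receive the colour prescribed by $F$. Then $E$ is within $O(\eta)$ of $F$ in $L^1$. By (10), $\mu_n\in\mathbb O$ outside a negligible event. Letting $\eta\to0$ gives
$$\liminf\frac1N\log\mathbb P[\mu_n\in\mathbb O]\ge-\mathcal J(\mu_F).\qquad\square$$

**Proof of Corollary 3.** Here $q=2$, $p=1-e^{-2\beta}$ and $\theta=m^*(\beta)$. The exact solution (see [24]) gives
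$$W=\{t:\ \cosh t_1+\cosh t_2\le\sinh2\beta+1/\sinh2\beta\}.$$
Expanding at $\sinh2\beta_c=1$, we see that $W/(\beta-\beta_c)$ converges to the disc of radius $4$. Thus $1/\xi\sim4(\beta-\beta_c)$, and $\sigma$ is the Euclidean norm. Theorem 2 gives the large deviation principle.

The event on the magnetization is $\{\mu_n(\overline Q)\le1-2v\}$. By the isoperimetric inequality, and because $v<\pi/4$, the infimum of $\mathcal J$ is $2\sqrt{\pi v}$ both on this closed set and on its interior. It is attained exactly when the minus phase is a disc of area $v$. This gives the stated rate. Since $\mathcal J$ is good, its infimum becomes strictly larger once a neighbourhood of the minimizers is removed. The concentration statement follows. $\square$
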